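\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Equilibria of branching random walks competing for space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study branching random walks on $\Z^d$ in which particles on the same site merge. The class contains all irreducible contact processes with exponentially decaying infection rates, and no symmetry is assumed. Without merging, branching random walks can have equilibrium states with exponential intensity. We show that these states have no counterpart once particles merge. In every dimension and for every drift, each equilibrium state is a mixture of the empty state and the upper invariant measure. The same holds for all entrance laws, and for the dual additive spin systems. Hence there are no standing or travelling fronts, the set of equilibria attracts all initial configurations uniformly, and the leading particle is not tight around any centering. The proof decomposes a hypothetical front into families and shows that their ancestral lines would have to be both rigid and tolerant to local changes.
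\end{abstract}
\maketitle

\section{Introduction}

\subsection{Classification of equilibrium states}
Let $d,N\geq 1$ and $\Lambda=\Z^d\times\Z_N$, so that each vertex of $\Z^d$ offers $N$ sites. The reader may take $N=1$. A site holds at most one particle. At rate $1$, a particle at $x$ is removed and offspring are placed on the set $x+\chi$. Here $\chi$, the \emph{cluster}, is an independent copy of a fixed random finite subset of $\Lambda$. An offspring landing on an occupied site merges with the occupant. We call this the \emph{coalescing branching dynamics}. Our aim is to find all its equilibrium states, that is, all its invariant probability measures.

For particles that do not merge, the question is classical; see~\cite{kallenberg,lmw}. Let $\varphi$ be the log-Laplace transform of the cluster intensity of a discrete-time branching random walk on $\R^d$. Kabluchko~\cite{kabluchko} showed that a Poisson population with intensity $e^{-\langle\lambda,x\rangle}dx$ converges to a non-trivial equilibrium if $\varphi(\lambda)=0$ and $\langle\lambda,\nabla\varphi(\lambda)\rangle>0$. On the line, outside a boundary case and the lattice case, he proved that these limits generate all equilibria of locally finite intensity. For branching Brownian motion, the boundary case was treated in~\cite{cgs}, and all locally finite equilibria were found in~\cite{ccsz}. Such an equilibrium is a standing front. It is crowded on one side and empty on the other, and the drift holds it in place.

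If $N$ is large and every offspring chooses its $\Z_N$-coordinate uniformly, merging is rare at the thinly populated edge of a front. It is therefore natural to ask whether standing fronts survive the competition for space. We make the following assumptions. Put $J(x)=\P[x\in\chi]$, and write $|x|$ for the norm of the $\Z^d$-component of $x$.
\begin{enumerate}
\item[(A1)] $\sum_{x}J(x)e^{\kappa|x|}<\infty$ for some $\kappa>0$.
\item[(A2)] The set $\{x: J(x)>0\}$ generates $\Lambda$ as a semigroup.
\item[(A3)] $\P[\chi=\emptyset]>0$.
\end{enumerate}
Two equilibria always exist, although they may coincide. One is the empty state $\delta_\emptyset$. The other is the upper invariant measure $\bar\nu$, the limit of the dynamics started with all sites occupied.

\begin{theorem}\label{theo:main}
Under \textup{(A1)--(A3)}, every equilibrium state of the coalescing branching dynamics has the form
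\begin{equation}\label{eq:mixture}
\beta\bar\nu+(1-\beta)\delta_\emptyset,\qquad \beta\in[0,1].
\end{equation}
\end{theorem}

For translation invariant equilibria, results of this kind go back to Harris~\cite{harris}. The point of Theorem~\ref{theo:main} is that there are no others.

\subsection{The contact process with drift}
Suppose that $\chi$ is either empty or of the form $\{0,x\}$. After a linear change of time we obtain the contact process with recovery rate $1$ and arbitrary infection rates $a(x)$, subject to (A1) and (A2).

For symmetric nearest-neighbour rates, Theorem~\ref{theo:main} follows from the complete convergence theorem of Bezuidenhout and Grimmett~\cite{bg}. Without symmetry, complete convergence can fail, because a population may survive and yet be carried away by the drift. Schonmann~\cite{schonmann} analysed this for the nearest-neighbour model on $\Z$. The block construction of~\cite{bg} was extended to asymmetric systems by Bezuidenhout and Gray~\cite{bgray}. For a discrete-time analogue, Hartarsky and Szab\'o~\cite{hs} proved that a surviving population asymptotically fills a region $tU$, where $U$ is convex and need not contain the origin.

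These methods describe what is seen at velocities inside or outside $U$. The delicate case for Theorem~\ref{theo:main} is the boundary case $0\in\partial U$. A suitably oriented front then has speed zero, and one must decide whether it stays in place. In dimension one the front is marked by a single particle, whose fluctuations can be studied directly; see~\cite{gp}. In high dimension one might expect rigid fronts, by analogy with Dobrushin's interfaces in the Ising model~\cite{dobrushin}. Theorem~\ref{theo:main} excludes them. We know of no earlier treatment of the boundary case for $d\geq2$. To our knowledge, Theorems~\ref{theo:entrance} and~\ref{theo:uniform} below are new for $d\geq 2$ even for symmetric nearest-neighbour rates.

\begin{remark}
Assumption (A2) cannot be dropped. If a contact process on $\Z^2$ infects only sideways and downwards, at large rates, then the process started from the lower half-plane converges to an equilibrium that is not translation invariant. The lattice matters as well: on a regular tree there can be infinitely many extremal equilibria~\cite{ds}.
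\end{remark}

\section{Properties of the coalescing branching dynamics}
Assumptions (A1)--(A3) are in force from now on.

\subsection{Notation}
We use the graphical representation; see~\cite{griffeath}. On each line $\{x\}\times\R$ place \emph{marks} according to a Poisson process of rate $1$, and attach a copy of $\chi$ to each mark, all independently. Let $\omega$ be the collection of marks. An \emph{open path} is a right-continuous, piecewise constant function $\pi$ with values in $\Lambda$ that obeys the following rule. If there is a mark with cluster $\chi$ at $(\pi(t-),t)$, then $\pi(t)\in\pi(t-)+\chi$, and otherwise $\pi(t)=\pi(t-)$. We write $(x,s)\to(y,t)$ if $s\leq t$ and an open path leads from $(x,s)$ to $(y,t)$. In this case $(x,s)$ is an \emph{ancestor} of $(y,t)$, and $(y,t)$ is a \emph{descendant} of $(x,s)$. For $B\subset\Lambda$ put
\[
\eta_t^B=\{y: B\times\{0\}\to(y,t)\},\qquad \hat\eta_t^B=\{x:(x,-t)\to B\times\{0\}\}.
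\]
The first process is the coalescing branching dynamics started from $B$. The second is the \emph{dual dynamics}. In it, each site $x$ is refreshed at rate $1$ and becomes occupied if and only if $x+\chi$ contains an occupied site. This is the general form of a translation invariant additive spin system without spontaneous births.

\subsection{Entrance laws and uniform convergence}
An \emph{entrance law} is a family $(\mu_t)_{t\in\R}$ of probability measures such that the dynamics carries $\mu_s$ to $\mu_t$ in time $t-s$, for all $s<t$. Equilibrium states give rise to entrance laws. So do time-periodic states and \emph{travelling fronts}, that is, laws which the dynamics carries to one of their translates. The next theorem therefore contains Theorem~\ref{theo:main}.

\begin{theorem}\label{theo:entrance}
Every entrance law of the coalescing branching dynamics is constant in time and has the form~\eqref{eq:mixture}. The same is true for the dual dynamics, with $\bar\nu$ denoting its own upper invariant measure.
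\end{theorem}

The voter model in dimension $d\geq 3$ shows that (A3) cannot be dropped from the second statement. Theorem~\ref{theo:entrance} gives a substitute for complete convergence which holds for every drift and is uniform in the initial configuration.

\begin{theorem}\label{theo:uniform}
The following statements hold for $\eta$, and also for $\hat\eta$.
\begin{enumerate}
\item If $t_i\to\infty$ and $B_i\subset\Lambda$ are arbitrary, then every weak limit point of the laws of $\eta_{t_i}^{B_i}$ has the form~\eqref{eq:mixture}.
\item For every finite $A\subset\Lambda$,
\[
\lim_{t\to\infty}\ \sup_{B\subset\Lambda}\P\big[\emptyset\neq\eta_t^B\cap A\neq\eta_t^\Lambda\cap A\big]=0.
\]
\end{enumerate}
\end{theorem}

Thus no choice of the initial configuration can deliver a front to a prescribed place at a prescribed late time.

\subsection{The leading particle}
Under suitable moment conditions, the maximum of a supercritical branching random walk without merging is tight, on survival, around a deterministic centering~\cite{abr}. Merging destroys this property in every dimension. Scalar products below ignore the $\Z_N$-coordinate.

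\begin{proposition}\label{prop:leader}
Let $e\in\R^d\setminus\{0\}$ and $M_t=\max\{\langle e,x\rangle: x\in\eta_t^{\{0\}}\}$, with $\max\emptyset=-\infty$. For every $K>0$,
\[
\lim_{t\to\infty}\ \sup_{r\in\R}\P[r\leq M_t\leq r+K]=0.
\]
\end{proposition}

This is a counterpart of the divergence of fluctuations in planar first-passage percolation, proved in~\cite{np,pp} by arguments that depend on the dimension being two.

\subsection{Eternal processes and their family structure}\label{sec:eternal}
It will suffice to observe the system at integer times. Let $\Gamma=\Lambda\times\Z$, let $o$ be its origin, and write $t(z)$ for the time coordinate of $z\in\Gamma$. A \emph{parent} of $z$ is an ancestor at time $t(z)-1$. A set $\xi\subset\Gamma$ is a \emph{solution} for $\omega$ if
\[
z\in\xi\quad\Longleftrightarrow\quad\text{some parent of $z$ belongs to $\xi$}.
\]
We write $\xi_n\subset\Lambda$ for its section at time $n$. The largest solution, denoted by $\bar\eta$, consists of the points that have ancestors at all earlier times. Its sections have law $\bar\nu$.

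On the space of pairs $(\omega,\xi)$, let $\F_{\leq n}$ be generated by the restrictions of $\omega$ and $\xi$ to times at most $n$. Let $\F_{>n}$ be generated by the marks after time $n$, and put $\F_{-\infty}=\bigcap_n\F_{\leq n}$. An \emph{eternal process} is a random pair $(\omega,\eta)$ in which $\omega$ is a graphical representation, $\eta$ is a solution for $\omega$, and $\F_{>n}$ is independent of $\F_{\leq n}$ for every $n$. We write $u(z)=\P[z\in\eta]$. All results above will be deduced from the following dichotomy.

\begin{proposition}\label{prop:dichotomy}
Let $(\omega,\eta)$ be an eternal process for which $\F_{-\infty}$ is trivial, and put $\alpha=\liminf_{n\to-\infty}\inf_{x\in\Lambda}u(x,n)$.
\begin{enumerate}
\item If $\alpha>0$, then $\eta=\bar\eta$ a.s.
\item If $\alpha=0$, then $\eta=\emptyset$ a.s.
\end{enumerate}
\end{proposition}

The main work lies in Part~2. We split $\eta$ into families of particles with common ancestors, as in the theory of independent branching~\cite{kallenberg,lmw,kabluchko}. An argument of Choquet--Deny type~\cite{deny} shows that the intensity of families is a mixture of exponentials $e^{-\langle\lambda,z\rangle}$ with $\lambda\neq0$. This parallels Kabluchko's classification. Spatially homogeneous infinite measures of a related kind are the eigenmeasures of Swart~\cite{swart}.

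So far there is no contradiction, and independent particles behave in just this way. However, a site holds only one particle, and only polynomially many sites are within reach. We show that this forces the height $\langle\lambda,\cdot\rangle$ of an ancestral line to move by only $O(\log\ell)$ in $\ell$ steps. A stationary sequence with such small fluctuations is rigid: its sum over a window cannot be changed without detection. On the other hand, a surgery on $\omega$ does change this sum at bounded cost. The proof uses neither a block construction nor a shape theorem.

\section{Proof of Proposition~\ref{prop:dichotomy}}

\subsection{Two lemmas on open paths}
For $w\in\Gamma$ with $t(w)\geq0$ put $G(w)=\P[o\to w]$ and $I(w)=-\log G(w)\geq 0$. Note that $G(x,0)=1_{x=0}$. The letter $C$ denotes constants depending only on the model.

We need the van den Berg--Kesten--Reimer inequality~\cite{reimer} in the form proved in~\cite{agh}. For a product probability measure on $\R^{\N}$ and Borel events $A_1,\ldots,A_k$, the probability that the $A_i$ are guaranteed by pairwise disjoint finite sets of coordinates is at most $\prod_i\P[A_i]$.

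\begin{lemma}\label{lem:paths}
The graphical representation has the following properties.
\begin{enumerate}
\item For $\ell\geq1$ we have $G(x,\ell)>0$ for all $x$, and $\sum_x\sqrt{G(x,\ell)}\leq(2\ell)^C$.
\item The number of ancestors of $o$ at time $-n$ is finite and tends a.s.\ to $0$ or to $\infty$. The same holds for the number of descendants at time $n$.
\item Fix $b\in\Lambda$ and $q\in(0,1]$. Retain each point of a $k$-element subset of $\Lambda$ independently with probability $q$. The probability that no retained $y$ satisfies $(y,0)\to(y+b,1)$ is at most $\eps_k=\eps_k(b,q)$, where $\eps_k\to0$ as $k\to\infty$.
\item There are $p_0>0$ and $\delta:\Lambda\to(0,1]$ with the following property. Let $v\in D\subset\Lambda$ and $v'\in D'\subset\Lambda$, and suppose that $\P[D\times\{0\}\to D'\times\{1\}]\leq p_0$. Then, with probability at least $\delta(v'-v)$,
\[
\{(y,y')\in D\times D':(y,0)\to(y',1)\}=\{(v,v')\}.
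\]
\item For $D,D'\subset\Lambda$ and $m<n$, the probability that there are $k$ open paths from $D\times\{m\}$ to $D'\times\{n\}$ with pairwise disjoint graphs is at most $\P[D\times\{m\}\to D'\times\{n\}]^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $v,v'$, use (A2) to choose distinct sites $v=v_0,\ldots,v_r=v'$ and values $\chi_i\ni v_{i+1}-v_i$ that $\chi$ takes with positive probability. Let $U$ be a finite set containing all $v_i$ and all $v_i+\chi_i$. Make these choices in a translation covariant way. With positive probability, the marks in $U\times(0,1]$ are exactly $\chi_0,\ldots,\chi_{r-1}$, located at $v_0,\ldots,v_{r-1}$ and occurring in this order. Then $(v,0)\to(v',1)$. Hence $G(x,\ell)>0$. Part~3 follows too, since a large set contains many points for which the sets $U$ are disjoint.

Bounding $G$ by the expected number of open paths and using (A1), we get $\sum_xG(x,\ell)e^{\kappa|x|}\leq e^{C\ell}$. So $G(x,\ell)\leq\min\{1,e^{C\ell-\kappa|x|}\}$, which gives Part~1 and the finiteness in Part~2.

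Put $\bar J=\sum_xJ(x)$, and let $D$ have at most $k$ points. During a unit time interval, no mark outside $D$ sends offspring into $D$ with probability at least $e^{-k\bar J}$. Independently, by (A3), each site of $D$ carries exactly one mark, an empty one, with probability bounded below in terms of $k$. In that case no open path crossing the interval starts or ends in $D$. Part~2 now follows from L\'evy's zero--one law.

For Part~4 take $p_0=e^{-\bar J}/2$. Let $E$ be the event that no open path avoiding $U$ joins $D\times\{0\}$ to $D'\times\{1\}$, and that no mark in $U^c\times(0,1]$ sends offspring to $v$. It depends only on the marks outside $U$, and $\P[E]\geq p_0$. Let $s<1$ be the last time in $(0,1]$ at which a mark outside $U$ sends offspring into $U$, with $s=0$ if there is none. Let $E'$ be the event that the marks in $U\times(0,1]$ all occur after time $s$ and consist of three consecutive rounds:
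\begin{itemize}
\item one empty mark at each site of $U\setminus\{v\}$;
\item the marks $\chi_0,\ldots,\chi_{r-1}$ as above;
\item one empty mark at each site of $U\setminus\{v'\}$.
\end{itemize}
On $E\cap E'$ we have $(v,0)\to(v',1)$. Moreover, any open path from $D\times\{0\}$ to $D'\times\{1\}$ meets $U$, and so lies in $U$ from time $s$ on. To survive the first round it must be at $v$ at time $s$, hence also at time $0$. To survive the last round it must end at $v'$. The conditional probability of $E'$ given the marks outside $U$ is a.s.\ positive, and its law depends only on $v'-v$. It therefore exceeds some $\delta'=\delta'(v'-v)>0$ outside an event of probability $p_0/2$. Thus $\P[E\cap E']\geq\delta'p_0/2$.

For Part~5, cut each time line into intervals of length $2^{-j}$. The marks in different cells are independent. Since no two marks occur at the same time, finitely many disjoint open paths use disjoint finite sets of cells once $j$ is large. Apply the van den Berg--Kesten--Reimer inequality and let $j\to\infty$.
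\end{proof}

\begin{remark}\label{rem:dual}
From here on we use only Lemma~\ref{lem:paths}, concatenation of open paths, translation invariance, and independence of the marks in disjoint time intervals. All of these are preserved by time reversal. Everything below therefore applies to the dual dynamics as well.
\end{remark}

A \emph{line} from $z\in\Gamma$ is a sequence $\gamma=(\gamma_0,\gamma_1,\ldots)$ in which $\gamma_0=z$ and $\gamma_{k+1}$ is a parent of $\gamma_k$. Fix an enumeration of $\Lambda\times\{1\}$. For $z\in\eta$, the \emph{canonical line} from $z$ is obtained by taking for $\gamma_{k+1}$ the parent of $\gamma_k$ in $\eta$ for which $\gamma_k-\gamma_{k+1}$ comes first.

\begin{lemma}\label{lem:entropy}
Almost surely, every line $\gamma$ satisfies, for every $\ell\geq1$,
\[
\limsup_{n\to\infty}\frac1n\sum_{k=1}^nI(\gamma_k-\gamma_{k+\ell})\leq C\log(2\ell).
\]
Hence, for each $\ell\geq1$ and $\eps>0$, there is a deterministic finite set $V_{\ell,\eps}\subset\Lambda\times\{\ell\}$ such that a.s., for every line, the set $\{k:\gamma_k-\gamma_{k+\ell}\in V_{\ell,\eps}\}$ has lower density at least $1-\eps$.
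\end{lemma}

\begin{proof}
Fix $z$ and $\ell$. Sum $\exp\{\frac12\sum_{i=1}^mI(z_{i-1}-z_i)\}$ over all chains $z_m\to\cdots\to z_0=z$ with time gaps $\ell$. The expectation of this sum is $(\sum_x\sqrt{G(x,\ell)})^m\leq(2\ell)^{Cm}$. By the Borel--Cantelli lemma, for large $m$ every such chain satisfies $\sum_{i=1}^mI(z_{i-1}-z_i)\leq2(C+1)m\log(2\ell)$. Apply this with $z=\gamma_1,\ldots,\gamma_\ell$. The second statement follows because $I(\cdot,\ell)$ has finite sublevel sets.
\end{proof}

\subsection{Proof of Part~1 of Proposition~\ref{prop:dichotomy}}
Let $\mu_n$ be the law of $\eta_n$, and write $\preceq$ for stochastic order. We first find a translation invariant law $\mu^*\neq\delta_\emptyset$ with $\mu^*\preceq\mu_n$ for all $n$.

For rational $q\in(0,1)$ and $m<n$, retain each point of $\eta_m$ independently with probability $q$ and run the dynamics until time $n$. Call the resulting law $\mu_n^{q,m}$. Along some sequence $m\to-\infty$, these laws converge to limits $\mu_n^q$ for all $n$ and $q$. As $q\downarrow0$, the $\mu_n^q$ decrease to a law $\mu_n^*\preceq\mu_n$.

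Let $A\subset\Lambda$ be the set of ancestors of $(0,n)$ at time $m$. It is independent of $\eta_m$. By concavity of $k\mapsto1-(1-q)^k$, the origin is occupied under $\mu_n^{q,m}$ with probability
\[
\E\big[1-(1-q)^{|A\cap\eta_m|}\big]\geq\inf_xu(x,m)\cdot\E\big[1-(1-q)^{|A|}\big].
\]
By Lemma~\ref{lem:paths}(2), the last expectation tends to $\P[o\in\bar\eta]\geq\alpha$. So the origin is occupied under $\mu_n^*$ with probability at least $\alpha^2$.

Let $\tau_b$ denote translation by $b\in\Lambda$. We claim that
\begin{equation}\label{eq:monotone}
\tau_b\mu_n^*\preceq\mu_{n+1}^*.
\end{equation}
Run two processes with the same marks until time $n+1$. Start the first at time $m+1$ from a $q'$-thinning of $\eta_m+b$, and the second at time $m$ from a $q$-thinning of $\eta_m$. Their final laws are $\tau_b\mu_n^{q',m}$ and $\mu_{n+1}^{q,m}$. Fix a site $v$, and condition on the set of $y\in\eta_m$ with $(y+b,m+1)\to(v,n+1)$. Suppose that it has $k$ elements. Then $v$ is occupied in the first process with probability at most $kq'$. By Lemma~\ref{lem:paths}(3), it is vacant in the second with probability at most $\eps_k(b,q)$. Both happen with probability at most $\sup_k\min\{kq',\eps_k(b,q)\}$, which does not depend on $m$ and tends to $0$ with $q'$. Testing against increasing local functions, and letting $m\to-\infty$, $q'\downarrow0$ and $q\downarrow0$ in this order, we obtain~\eqref{eq:monotone}.

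By~\eqref{eq:monotone}, the laws $\mu_n^*$ decrease as $n\to-\infty$ to a law $\mu^*$ with $\tau_b\mu^*\preceq\mu^*$ for all $b$. This law has the required properties. Write $\mu^*=\beta\mu'+(1-\beta)\delta_\emptyset$, where $\beta>0$ and $\mu'$ is translation invariant with no mass on $\emptyset$.

The rest follows Harris~\cite{harris}. Let $\zeta$ have law $\mu'$ and be independent of the marks. Given $\eps>0$, choose a finite $V\subset\Lambda$ with $\P[\zeta\cap V=\emptyset]<\eps$. Let $A\subset\Lambda$ be finite. With probability at least $1-2\eps$, at least half of the points $y\in A$ satisfy $\zeta\cap(y+V)\neq\emptyset$. In that case $|(\zeta+b)\cap A|\geq|A|/(2|V|)$ for some $b\in-V$. Lemma~\ref{lem:paths}(3) now gives
\begin{equation}\label{eq:harris}
\P[\zeta\times\{0\}\to A\times\{1\}]\to1\quad\text{uniformly as }|A|\to\infty.
\end{equation}

For a finite $W\subset\Gamma$, consider the event that every point of $W$ having an ancestor at time $m$ has one in $\eta_m$. It implies $\eta\cap W=\bar\eta\cap W$. It depends only on $\eta_m$ and the later marks, and it is increasing in $\eta_m$. By $\mu_m\succeq\mu^*$, \eqref{eq:harris} and Lemma~\ref{lem:paths}(2), its probability is at least $\beta-o(1)$ as $m\to-\infty$. Letting $W\uparrow\Gamma$ gives $\P[\eta=\bar\eta]\geq\beta$. Since a solution is determined by its past, the event $\{\eta=\bar\eta\}$ agrees a.s.\ with an event of $\F_{-\infty}$. It therefore has probability $1$.\qed

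\subsection{Surgery in the distant past}
In this subsection $(\omega,\eta)$ is an arbitrary eternal process. For $w\in\Gamma$, let $\P^w$ be the law of its translate by $-w$. This is again the law of an eternal process, and $\P^w[z\in\eta]=u(z+w)$.

Fix $w$ and an integer $\ell\geq0$ such that $\ell':=\ell+t(w)\geq0$. The \emph{surgery at time $-k$} produces a new pair $(\omega^{(k)},\eta^{(k)})$ as follows.
\begin{itemize}
\item Keep the marks after time $-k$, and discard those in $(-k-\ell,-k]$.
\item Translate the part of $(\omega,\eta)$ up to time $-k-\ell$ by $-w$. It then ends at time $-k-\ell'$.
\item Fill the time interval $(-k-\ell',-k]$ with fresh independent marks, and continue $\eta^{(k)}$ as a solution.
\end{itemize}
For every $k$, the pair $(\omega^{(k)},\eta^{(k)})$ has law $\P^w$.

By a \emph{random line} we mean a line in $\eta$, from a fixed point, that is chosen as a measurable function of $(\omega,\eta)$ on some event $E$.

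\begin{lemma}\label{lem:coupling}
\begin{enumerate}
\item Every sequence of integers tending to $\infty$ has a subsequence $(n_j)$ with the following property. On an extended probability space there is $\eta'$ such that $(\omega,\eta')$ has law $\P^w$ and
\begin{equation}\label{eq:coupling}
\E[f\,1_{\gamma\subset\eta'}]\geq\limsup_{j\to\infty}\E\Big[f\cdot\frac1{n_j}\sum_{k=1}^{n_j}G(\gamma_k-\gamma_{k+\ell}+w)\Big]
\end{equation}
for every random line $\gamma$ and every bounded measurable $f=f(\omega,\eta)\geq0$ vanishing off $E$.
\item For every $w\in\Gamma$ there are a constant $c(w)>0$ and a random set $\eta'$ such that $(\omega,\eta')$ has law $\P^w$ and a.s., simultaneously for all lines $\gamma\subset\eta$,
\[
\P[\gamma\subset\eta'\mid\omega,\eta]\geq c(w).
\]
If $t(w)\geq1$, one can take $c(w)=G(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be independent of everything else and uniform on $\{1,\ldots,n_j\}$. The laws of $(\omega,\eta,\eta^{(k)})$ are tight. Choose the subsequence so that they converge to the law of some triple $(\omega,\eta,\eta')$. Since $\omega^{(k)}=\omega$ after time $-k$, the pair $(\omega,\eta')$ has law $\P^w$.

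The law of $(\omega,\eta)$ does not depend on $j$. Approximating $f$ in $L^1$ by continuous functions, we get $\E[f1_{z\in\eta^{(k)}}]\to\E[f1_{z\in\eta'}]$ for every $z$. Splitting according to the value of $\gamma_m$, we get the same with $\gamma_m$ in place of $z$. We may suppose that $t(\gamma_0)=0$, since a shift of indices does not affect the averages. The point $\gamma_{k+\ell}-w$ lies in $\eta^{(k)}$, and the fresh marks connect it to $\gamma_k$ with conditional probability $G(\gamma_k-\gamma_{k+\ell}+w)$. If they do and $k\geq m$, then $\gamma_m\in\eta^{(k)}$. So $\E[f1_{\gamma_m\in\eta'}]$ is at least the right-hand side of~\eqref{eq:coupling}. The events $\{\gamma_m\in\eta'\}$ decrease to $\{\gamma\subset\eta'\}$, and Part~1 follows.

For Part~2 choose $\ell\geq1$ with $\ell'\geq1$. By Lemma~\ref{lem:entropy} and Fatou's lemma, the right-hand side of~\eqref{eq:coupling} is at least $c(w)\E f$, where
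\[
c(w)=\tfrac12\min\{G(b+w):b\in V_{\ell,1/2}\}>0.
\]
If $t(w)\geq1$, the choice $\ell=0$ gives $c(w)=G(w)$ instead. Applying this to canonical lines, we find that a.s.\ $\P[z\in\eta'\mid\omega,\eta]\geq c(w)$ for all $z\in\eta$. For any line in $\eta$, take $z=\gamma_m$ and let $m\to\infty$.
\end{proof}

In particular,
\begin{equation}\label{eq:harnack}
u(z+w)\geq c(w)u(z),\qquad z,w\in\Gamma.
\end{equation}

We also need a surgery that preserves one line and cuts all the others. Let $t(w)\leq0$ and $\ell=1-t(w)$, so that $\ell'=1$. Let $\gamma$ be a random line, defined on $E$, from a point $z$ with $t(z)=0$. Call the surgery at time $-k$ \emph{clean} if $\gamma_k$ is the only ancestor of $z$ in $\eta^{(k)}$ at time $-k$, and $\gamma_{k+\ell}-w$ is its only parent in $\eta^{(k)}$.

\begin{lemma}\label{lem:clean}
For every $\eps>0$ there is $\delta>0$, depending only on $w$, $\eps$ and the model, for which the following holds. There are events $E_k\subset E$, determined by $(\omega,\eta)$, such that on $E_k$ the surgery at time $-k$ is clean with conditional probability at least $\delta$ given $(\omega,\eta)$, and
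\[
\liminf_{n\to\infty}\frac1n\sum_{k=1}^n\P[E_k]\geq\P[E]-\frac{u(z+w)}{p_0}-\eps.
\]
\end{lemma}

\begin{proof}
Put $P_k=\P[z\in\eta^{(k)}\mid\omega,\eta]$, so that $\E P_k=u(z+w)$. Let
\[
E_k=E\cap\{P_k\leq p_0\}\cap\{\gamma_k-\gamma_{k+\ell}\in V_{\ell,\eps}\}.
\]
The bound on $\P[E_k]$ follows from Markov's inequality and Lemma~\ref{lem:entropy}. On $E_k$, apply Lemma~\ref{lem:paths}(4) to the fresh marks, with $D=\eta^{(k)}_{-k-1}$ and with $D'$ the set of ancestors of $z$ at time $-k$.
\end{proof}

\subsection{Families have exponential intensity}
For the rest of Section~3, the eternal process $(\omega,\eta)$ has trivial $\F_{-\infty}$ and $\alpha=0$. These assumptions are invariant under translations. By~\eqref{eq:harnack} there is a sequence $w_i\in\Gamma$ such that
\begin{equation}\label{eq:wi}
t(w_i)\to-\infty\qquad\text{and}\qquad u(z+w_i)\to0\quad\text{for every }z\in\Gamma.
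\end{equation}

A \emph{family} is a non-empty solution $\xi$ in which any two points have a common ancestor in $\xi$. For a line $\gamma$, the set $[\gamma]$ of all descendants in $\Gamma$ of its points is a family. Conversely, every family containing $z$ equals $[\gamma]$ for some line from $z$: enumerate its points, pass to successive common ancestors, and join these. For every $n$, a solution is determined by its restriction to times at most $n$, and this restriction decides whether it is a family.

Let $R_z$ be the number of families $\xi$ with $z\in\xi\subset\eta$, and put $Z_z=\E[R_z\mid\omega]$. Events such as $\{R_z\geq k\}$ are analytic, hence universally measurable. Since $R_z$ depends only on the past up to time $t(z)$, the variable $Z_z$ is a function of the marks up to that time.

\begin{lemma}\label{lem:finite}
For every $z$ we have $Z_z<\infty$ a.s., and $Z_{z+w_i}\to0$ in probability.
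\end{lemma}

\begin{proof}
Put $F_z=\P[z\in\eta\mid\omega]$. We first show that
\begin{equation}\label{eq:geometric}
\P[R_z\geq k\mid\omega]\leq F_z^k.
\end{equation}
Suppose that $t(z)=0$. Let $B_n$ be the event that there are $k$ open paths on $(-\infty,0]$ that end at $z$, lie in $\eta$ at integer times, and are pairwise disjoint on $(-\infty,-n]$. Two paths that meet at arbitrarily early times generate the same family. So the events $B_n$ increase to an event containing $\{R_z\geq k\}$.

Let $A_n$ be the set of ancestors of $z$ at time $-n$. For $m>n$, the event $B_n$ requires $k$ disjoint open paths from $\eta_{-m}\times\{-m\}$ to $A_n\times\{-n\}$. By Lemma~\ref{lem:paths}(5), on $\{A_n=A\}$,
\[
\P[B_n\mid\F_{>-n}]\leq\E\big[\P[\eta_{-n}\cap A\neq\emptyset\mid\F_{\leq-m}]^k\big].
\]
Since $\F_{-\infty}$ is trivial, the right-hand side tends to $\P[\eta_{-n}\cap A\neq\emptyset]^k$ as $m\to\infty$. Therefore
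\[
\P[B_{n'}\mid\F_{>-n}]\leq\P[z\in\eta\mid\F_{>-n}]^k,\qquad n'\leq n.
\]
Letting $n\to\infty$ and then $n'\to\infty$ proves~\eqref{eq:geometric}.

It follows that $Z_z\leq F_z/(1-F_z)$. As $\E F_z=u(z)$, \eqref{eq:wi} gives $Z_{z+w_i}\to0$ in probability. In the coupling of Lemma~\ref{lem:coupling}(2), each family in $\eta$ is contained in $\eta'$ with conditional probability at least $c(w)$. Hence $c(w)Z_z$ is bounded by a variable with the law of $Z_{z+w}$. So $\P[Z_z=\infty]\leq\P[Z_{z+w_i}=\infty]\to0$.
\end{proof}

\begin{lemma}\label{lem:nested}
Almost surely, no family in $\eta$ is a proper subset of another family in $\eta$.
\end{lemma}

\begin{proof}
If $\xi\subsetneq\xi'$ are families, then $\xi_n$ and $\xi'_n\setminus\xi_n$ are non-empty for all sufficiently negative $n$. Suppose that the lemma fails. After a translation, there are then points $z,z'$ at time $0$ for which the following event $E$ has positive probability: there are families $\xi\subset\xi'\subset\eta$ with $z\in\xi$ and $z'\in\xi'\setminus\xi$. By~\eqref{eq:wi}, we can fix $\eps>0$ and $w$ with $t(w)\leq0$ such that
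\[
a:=\P[E]-u(z+w)/p_0-\eps>0.
\]

Let $D_m$ be the event that $z$ has an ancestor in $\eta$ at time $-m$ which is not an ancestor of $z'$. These events decrease to some event $D_\infty$. Fix $m$. On $E$, an ancestor of $z$ in $\xi$ at time $-m$ is not an ancestor of $z'$, but it has a common ancestor with $z'$ in $\xi'$. So there is a random line $\gamma$ from $z$, defined on $E$, such that $\gamma_m\not\to z'$ and $\gamma_k\to z'$ for all large $k$. To choose it measurably, take the first suitable finite initial segment and continue canonically.

If $\gamma_k\to z'$ and the surgery at time $-k$ is clean, then $(\omega^{(k)},\eta^{(k)})$ belongs to $D_m\setminus D_k$. Lemma~\ref{lem:clean} gives $\P^w[D_m\setminus D_\infty]\geq\delta a$, where $\delta$ does not depend on $m$. This is impossible for large $m$.
\end{proof}

Define the \emph{intensity of families}, a measure on the space of pairs $(\omega,\xi)$, by
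\[
\Psi(T)=\E\,\#\{\xi\subset\eta:\ \xi\text{ is a family and }(\omega,\xi)\in T\}.
\]
Let $\Psi^w$ be its translate by $-w$. This is the intensity of families under $\P^w$.

\begin{lemma}\label{lem:exponent}
There is a measurable function $\lambda=\lambda(\omega,\xi)$ with values in $\R^{d+1}$ such that
\[
\Psi^w=e^{-\langle\lambda,w\rangle}\Psi,\qquad w\in\Gamma.
\]
Moreover, $\Psi$-a.e., we have $\lambda\neq0$ and $\langle\lambda,w\rangle\leq I(w)$ for all $w$ with $t(w)\geq1$.
\end{lemma}

\begin{proof}
The set $\{z\in\xi,\ Z_z(\omega)<K\}$ has $\Psi$-measure at most $K$. By Lemma~\ref{lem:finite}, the measure $\Psi$ and its translates are therefore $\sigma$-finite on every $\F_{\leq n}$. Lemma~\ref{lem:coupling}(2) gives
\begin{equation}\label{eq:psi}
\Psi^w\geq c(w)\Psi,\qquad w\in\Gamma.
\end{equation}
Using this for $w$ and $-w$, we see that the density $r_w=d\Psi^w/d\Psi$ exists and is positive. For each $n$, both $\Psi$ and $\Psi^w$ are products of their restrictions to $\F_{\leq n}$ with the law of the marks after time $n$. So $r_w$ has an $\F_{\leq n}$-measurable version for each $n$, and hence an $\F_{-\infty}$-measurable version.

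We claim that every $T\in\F_{-\infty}$ is translation invariant up to $\Psi$-null sets. Let $\eta^T$ be the union of the families $\xi\subset\eta$ with $(\omega,\xi)\in T$. It is a solution, and its past up to any time $n$ is determined by that of $(\omega,\eta)$. So $(\omega,\eta^T)$ is an eternal process. Let $\gamma$ be a line in $\eta^T$. Each $\gamma_k$ lies in one of the families forming $\eta^T$, and that family contains $\gamma_0$. Only finitely many families in $\eta$ contain $\gamma_0$. Hence one of the families forming $\eta^T$ contains all of $\gamma$, and by Lemma~\ref{lem:nested} it equals $[\gamma]$. This shows that the intensity of families of $\eta^T$ is exactly the restriction $\Psi|_T$.

Lemma~\ref{lem:coupling}(2), applied to $\eta^T$, now shows that the translate of $\Psi|_T$ by $-w$ dominates $c(w)\Psi|_T$. Thus $T$ is contained in its translate up to a null set. The same argument applies to the complement of $T$, and the claim follows.

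Consequently each $r_w$ is a.e.\ translation invariant. Translating the identity $\Psi^w=r_w\Psi$ by $-w'$ gives $r_{w+w'}=r_wr_{w'}$ a.e. So $w\mapsto-\log r_w$ is a homomorphism from $\Gamma$ to $\R$, which we write as $\langle\lambda,w\rangle$. The bound $\langle\lambda,w\rangle\leq I(w)$ is~\eqref{eq:psi} with $c(w)=G(w)$.

Finally, $\Psi^w\geq\Psi|_{\{\lambda=0\}}$ for all $w$. Consider the conditional expectation, given $\omega$, of the number of families in $\eta$ that contain $z$ and have $\lambda=0$. For each $i$ it is bounded by a variable with the law of $Z_{z+w_i}$. By Lemma~\ref{lem:finite} it vanishes.
\end{proof}

\subsection{A rigidity lemma}
The next lemma is a form of number rigidity in the sense of Ghosh and Peres~\cite{ghosh}. For square integrable sequences, such statements follow from Kolmogorov's interpolation criterion; see~\cite{bdq}. We only control first moments. We use instead the weak type inequality for the discrete Hilbert transform~\cite{cotlar,petersen}: there is an absolute constant $C_0$ such that
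\begin{equation}\label{eq:weak}
\#\Big\{j\in\Z:\Big|\sum_{0<|k|\leq L}\frac{a_{j+k}}k\Big|>y\Big\}\leq\frac{C_0}y\sum_{i\in\Z}|a_i|
\end{equation}
for all real sequences $(a_i)$, all $L\geq1$ and all $y>0$.

Let $\X=(\Lambda\times\{1\})^{\Z}$, with shift $\sigma$. For $X\in\X$ put $S_m=X_1+\dots+X_m$. For $w\in\Gamma$ with $t(w)=1-\ell\leq0$, define a continuous map $\iota_w:\X\to\X$ by
\[
\iota_wX=(\ldots,X_{-1},X_0,\ S_\ell+w,\ X_{\ell+1},X_{\ell+2},\ldots),
\]
where the term $S_\ell+w$ has index $1$.

\begin{lemma}\label{lem:rigid}
For each such $w$ there is a Borel set $B_w\subset\X$, null for every finite shift invariant measure, with the following property. Let $\rho$ be an ergodic shift invariant law on $\X$, and let $\lambda\in\R^{d+1}$ satisfy
\begin{equation}\label{eq:log}
\liminf_{L\to\infty}\frac1{L\log L}\sum_{m=1}^L\E_\rho|\langle\lambda,S_m\rangle|<\infty.
\end{equation}
If $\langle\lambda,w\rangle\neq0$, then $\iota_wX\in B_w$ for $\rho$-a.e.\ $X$.
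\end{lemma}

\begin{proof}
We first show that the image measure $\iota_w\rho$ is singular with respect to $\rho$. Put $Y_k=\langle\lambda,X_k\rangle$, and define $H_k$, $k\in\Z$, by $H_0=0$ and $H_k-H_{k-1}=Y_k$. By~\eqref{eq:log}, $Y_1$ is integrable and has mean zero. Let
\[
\Theta_L=\frac1{\log L}\sum_{0<|k|\leq L}\frac{H_k}k.
\]
The kernel $1/k$ is odd, so $\Theta_L\circ\sigma^j=(\log L)^{-1}\sum_{0<|k|\leq L}H_{j+k}/k$. Apply~\eqref{eq:weak} to $a_i=H_i1_{|i|\leq2L}$, count only $j\in\{1,\ldots,L\}$, and take expectations. This gives
\[
\rho[|\Theta_L|>y]\leq\frac{2C_0}{yL\log L}\sum_{m=1}^{2L}\E_\rho|H_m|.
\]
By~\eqref{eq:log}, along some sequence $L\to\infty$ the variables $\Theta_L$ converge in law to a finite variable $\Theta$. We restrict $L$ to this sequence.

Convergence of Ces\`aro means implies convergence of logarithmic means. The ergodic theorem therefore gives, $\rho$-a.s.,
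\begin{align}
\Theta_L\circ\sigma-\Theta_L&=\frac1{\log L}\sum_{0<|k|\leq L}\frac{Y_{k+1}}k\to0,\label{eq:shift}\\
\Theta_L\circ\iota_w-\Theta_L&=\frac1{\log L}\sum_{k=1}^L\frac{\langle\lambda,w\rangle+H_{k+\ell-1}-H_k}k\to\langle\lambda,w\rangle.\label{eq:insert}
\end{align}
Let $g$ be bounded and Lipschitz. By~\eqref{eq:shift}, every weak limit point of $g(\Theta_L)$ in $L^2(\rho)$ is shift invariant, and so equals the constant $\E g(\Theta)$. Hence $\Theta_L$ converges in law to $\Theta$ under every probability measure that is absolutely continuous with respect to $\rho$. This is Eagleson's argument~\cite{eagleson}.

Suppose that $\iota_w\rho$ is not singular. By the Lebesgue decomposition, there is a probability measure $\rho'\ll\rho$ with $\iota_w\rho'\ll\rho$. Under $\rho'$, both $\Theta_L$ and $\Theta_L\circ\iota_w$ converge in law to $\Theta$. By~\eqref{eq:insert}, $\Theta+\langle\lambda,w\rangle$ then has the same law as $\Theta$, which is impossible.

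It remains to define $B_w$. Let $\rho_X$ be the weak limit of $\frac1n\sum_{k=1}^n\delta_{\sigma^kX}$, when it exists. Note that $\rho_{\iota_wX}=\rho_X$. Let $B_w$ be the set of $X$ for which $\rho_X$ exists and
\[
\frac{(\iota_w\rho_X)\{X':X'_i=X_i\text{ for }|i|\leq r\}}{\rho_X\{X':X'_i=X_i\text{ for }|i|\leq r\}}\to\infty\qquad\text{as }r\to\infty,
\]
where a fraction with zero denominator is read as $\infty$. For ergodic $\rho$ we have $\rho_X=\rho$ a.s., both under $\rho$ and under $\iota_w\rho$. By the convergence theorem for likelihood ratios, $\rho(B_w)=0$, and $(\iota_w\rho)(B_w)=1$ whenever $\iota_w\rho$ is singular with respect to $\rho$. By ergodic decomposition, $B_w$ is null for every finite shift invariant measure.
\end{proof}

\subsection{Proof of Part~2 of Proposition~\ref{prop:dichotomy}}
On $\{o\in\eta\}$, let $\gamma$ be the canonical line from $o$, and put $\lambda=\lambda(\omega,[\gamma])$ and $Z=Z_o(\omega)$. The law of $(\omega,[\gamma])$, restricted to this event, is dominated by $\Psi$. So Lemma~\ref{lem:exponent} gives, a.s.\ on $\{o\in\eta\}$,
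\begin{equation}\label{eq:lambda}
\lambda\neq0,\qquad\langle\lambda,w\rangle\leq I(w)\quad\text{for all $w$ with }t(w)\geq1.
\end{equation}

Put $X_k=\gamma_{k-1}-\gamma_k$ for $k\geq1$ and $X_k=(0,1)$ for $k\leq0$. Define measures of total mass $u(o)$ by
\[
Q_n(\cdot)=\frac1n\sum_{k=1}^n\P\big[o\in\eta,\ (\lambda,Z,\sigma^kX)\in\cdot\,\big].
\]
They are tight by Lemma~\ref{lem:entropy}. Let $Q$ be their limit along a subsequence $(n_j)$, and denote its coordinates again by $(\lambda,Z,X)$. The measure $Q$ is invariant under the shift of $X$, and $(\lambda,Z)$ has the same law under $Q$ as under every $Q_n$.

\medskip
\emph{Step 1: the line has logarithmic fluctuations.} Apply Lemma~\ref{lem:entropy} to bounded truncations of $I$, use the reverse Fatou lemma, and remove the truncation. This gives
\begin{equation}\label{eq:QI}
\int I(S_\ell)\,dQ\leq C\log(2\ell),\qquad\ell\geq1.
\end{equation}

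Fix $K\geq1$ and $z\in\Lambda\times\{\ell\}$. We apply Lemma~\ref{lem:coupling}(1) with $w=-z$, along a subsequence of $(n_j)$. Here $\ell'=0$, so the surgery simply deletes $\ell$ time steps, and $G(\gamma_k-\gamma_{k+\ell}-z)$ is the indicator of $\{\gamma_k-\gamma_{k+\ell}=z\}$. Take
\[
f=1_{\{o\in\eta,\,Z<K\}}\min\{e^{-\langle\lambda,z\rangle},M\}.
\]
If $\gamma\subset\eta'$, then $[\gamma]$ is a family in $\eta'$ containing $o$. By Lemma~\ref{lem:exponent},
\[
\E[f1_{\gamma\subset\eta'}]\leq\int_{\{o\in\xi,\,Z_o<K\}}e^{-\langle\lambda,z\rangle}\,d\Psi^{-z}=\Psi(o\in\xi,\ Z_o<K)\leq K.
\]
Using~\eqref{eq:coupling} and lower semicontinuity, and letting $M\to\infty$, we obtain
\[
\int_{\{Z<K,\,S_\ell=z\}}e^{-\langle\lambda,z\rangle}\,dQ\leq K.
\]
Multiply by $\sqrt{G(z)}$ and sum over $z$. With $W_\ell=-\langle\lambda,S_\ell\rangle-\frac12I(S_\ell)$, Lemma~\ref{lem:paths}(1) gives
\[
\int_{\{Z<K\}}e^{W_\ell}\,dQ\leq K(2\ell)^C.
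\]
Since $y^+\leq a+e^{y-a}$ for $a\geq0$, it follows that $\int_{\{Z<K\}}W_\ell^+\,dQ\leq1+\log(K(2\ell)^C)$. By~\eqref{eq:lambda}, we have $|\langle\lambda,S_\ell\rangle|\leq I(S_\ell)+W_\ell^+$. Together with~\eqref{eq:QI}, this gives a constant $C_K$ such that
\begin{equation}\label{eq:fluct}
\int_{\{Z<K\}}|\langle\lambda,S_\ell\rangle|\,dQ\leq C_K\log(2\ell),\qquad\ell\geq1.
\end{equation}

In each ergodic component of $Q$, the pair $(\lambda,Z)$ is constant and $X$ has an ergodic law $\rho$. By~\eqref{eq:fluct} and Fatou's lemma, almost every component satisfies~\eqref{eq:log}. Lemma~\ref{lem:rigid} shows that, for every $w$ with $t(w)\leq0$,
\begin{equation}\label{eq:detect}
\iota_wX\in B_w\qquad Q\text{-a.e.\ on }\{\langle\lambda,w\rangle\neq0\}.
\end{equation}

\medskip
\emph{Step 2: the line tolerates local changes.} Fix $\eps>0$ and $w$ with $t(w)=1-\ell\leq0$. Apply Lemma~\ref{lem:clean} to $\gamma$, with $z=o$ and $E=\{o\in\eta\}$.

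Suppose that the surgery at time $-k$ is clean. For $i\leq k$, the ancestors of $o$ in $\eta^{(k)}$ at time $-i$ all descend from $\gamma_k$. They therefore belong to $\eta$, and they include $\gamma_i$. It follows that the canonical line from $o$ in $\eta^{(k)}$ is
\[
\gamma_0,\ldots,\gamma_k,\ \gamma_{k+\ell}-w,\ \gamma_{k+\ell+1}-w,\ldots
\]
Its sequence of steps, shifted by $\sigma^k$, is $\iota_w\sigma^kX$.

Define $\tilde Q_n$ like $Q_n$, but with the $k$-th term restricted to $E_k$. Let $Q'_n$ be the $X$-marginal of the analogue of $Q_n$ for the law $\P^w$. Since $(\omega^{(k)},\eta^{(k)})$ has law $\P^w$, we have shown that
\[
\delta\,\tilde Q_n[\iota_wX\in\cdot\,]\leq Q'_n.
\]
Pass to limits $\tilde Q$ and $Q'$ along a subsequence of $(n_j)$. The inequality is preserved, because $\iota_w$ is continuous. Moreover, $Q'$ is shift invariant, $\tilde Q\leq Q$, and $Q-\tilde Q$ has mass at most $u(w)/p_0+\eps$. By~\eqref{eq:detect},
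\[
\delta\,\tilde Q[\langle\lambda,w\rangle\neq0]\leq Q'(B_w)=0.
\]
Since $\eps$ was arbitrary, we conclude that
\begin{equation}\label{eq:final}
Q[\langle\lambda,w\rangle\neq0]\leq u(w)/p_0\qquad\text{whenever }t(w)\leq0.
\end{equation}

\medskip
\emph{Step 3: conclusion.} Let $z\in\Gamma$, and apply~\eqref{eq:final} to $w_i$ and to $z+w_i$. By~\eqref{eq:wi},
\[
Q[\langle\lambda,z\rangle\neq0]\leq\frac{u(w_i)+u(z+w_i)}{p_0}\to0.
\]
Thus $\lambda=0$ holds $Q$-a.e. By~\eqref{eq:lambda}, the total mass $u(o)$ of $Q$ must be zero. Now~\eqref{eq:harnack} gives $u\equiv0$, that is, $\eta=\emptyset$ a.s.\qed

\section{Proof of Theorems~\ref{theo:main}, \ref{theo:entrance}, \ref{theo:uniform} and Proposition~\ref{prop:leader}}

\subsection{Proof of Theorems~\ref{theo:main} and~\ref{theo:entrance}}
It suffices to consider entrance laws $(\mu_n)_{n\in\Z}$ indexed by the integers. Every point has finitely many parents, so the time-one transition operator is Feller. These entrance laws therefore form a compact convex set.

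By Kolmogorov's extension theorem, each entrance law is the sequence of marginals of an eternal process. The law of this process is unique, since its restriction to times from $n$ on is determined by $\mu_n$. Conditioning an eternal process on an event of $\F_{-\infty}$ gives another eternal process. Hence $\F_{-\infty}$ is trivial for every extreme entrance law. By Proposition~\ref{prop:dichotomy}, the only extreme points are the constant sequences $\bar\nu$ and $\delta_\emptyset$. The Krein--Milman theorem gives the first statement of Theorem~\ref{theo:entrance}, and Remark~\ref{rem:dual} gives the second. Theorem~\ref{theo:main} is a special case.\qed

\subsection{Proof of Theorem~\ref{theo:uniform}}
Start the $i$-th process from $B_i$ at time $-t_i$. Every subsequence has a further subsequence along which the laws at all integer times converge. By the Feller property, the limits form an entrance law. So they all equal $\beta\bar\nu+(1-\beta)\delta_\emptyset$ for a single $\beta$. This proves Part~1.

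For Part~2, work along such a subsequence and fix $m\geq1$. For $t_i\geq m$, the event in question implies the following one: some point of $A\times\{0\}$ has an occupied ancestor at time $-m$, and another has ancestors at time $-m$ but no occupied one. The conditional probability of this event is a continuous function of the configuration at time $-m$, and it vanishes at $\emptyset$. So the probability of the event converges to $\beta$ times its probability for the process $\bar\eta$. The latter is at most
\[
|A|\cdot\P[o\text{ has an ancestor at time }-m,\ o\notin\bar\eta],
\]
which tends to $0$ as $m\to\infty$. The same proof applies to $\hat\eta$.\qed

\subsection{Proof of Proposition~\ref{prop:leader}}
The measures~\eqref{eq:mixture} are translation invariant, and $\P[\eta_t^{\{x\}}\cap B\neq\emptyset]=\P[x\in\hat\eta_t^B]$. Part~1 of Theorem~\ref{theo:uniform}, applied to $\hat\eta$, therefore gives
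\[
\lim_{t\to\infty}\ \sup_{B\subset\Lambda}\big|\P[\eta_t^{\{x\}}\cap B\neq\emptyset]-\P[\eta_t^{\{0\}}\cap B\neq\emptyset]\big|=0
\]
for every $x\in\Lambda$. Choose $x$ with $\langle e,x\rangle>K$, and take $B=\{y:\langle e,y\rangle>r+K\}$. The difference above equals $\P[r+K-\langle e,x\rangle<M_t\leq r+K]$, which is at least $\P[r\leq M_t\leq r+K]$.\qed

\end{document}
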